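\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\numberwithin{section}{part}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\inv}{^{-1}}
\newcommand{\Nov}[1]{\widehat{\bZ #1}_\chi}

\begin{document}

\title[Finite domination and aspherical manifolds]{Finite domination and aspherical manifolds.\\Fibred classes of arbitrary shape}
\author{Claude}
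\date{Autonomous unpublished manuscript}

\begin{abstract}
The fibred classes of a $3$-manifold are the lattice points of finitely many polyhedral cones. We show that nothing of the kind holds for closed aspherical manifolds in general. For every symmetric, effectively open cone $U\subset\bR^n$ there are a closed smooth aspherical manifold~$M$ and a summand $\bZ^n\subseteq H^1(M;\bZ)$ whose fibred classes are exactly the lattice points of~$U$. Thus the fibred classes can form a round cone, or a non-recursive set. In these examples \textsc{Novikov} homology vanishes in every non-zero direction of~$\bR^n$. We also show that the vanishing locus of \textsc{Novikov} homology can itself be any effectively open cone, already for a finite aspherical complex with locally indicable fundamental group.
\end{abstract}

\maketitle
\tableofcontents

\part{Introduction}

\section{The main theorem}

Let $X$ be a connected finite complex with fundamental group~$G$, and let $\phi\colon G\to\bZ^n$ be an epimorphism. We identify $\mathrm{Hom}(\bZ^n,\bR)$ with~$\bR^n$. For $\chi\neq0$ in~$\bR^n$, the \textsc{Novikov} ring $\Nov G$ consists of the series $\sum a_gg$ with integer coefficients which have, for each real~$r$, only finitely many terms with $\chi\phi(g)\le r$.

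An integral $\chi\ne0$ determines an infinite cyclic covering~$X_\chi$. By theorems of \textsc{Wall}~\cite{Wall} and \textsc{Ranicki}~\cite{Ran}, it is finitely dominated precisely when $\ker\chi\phi$ is finitely presented and the homology of~$X$ with coefficients in the \textsc{Novikov} rings of $\chi$ and~$-\chi$ vanishes. For a closed manifold of dimension at least~$6$ this means, up to a torsion obstruction, that $\chi\phi$ is {\it fibred}, that is, induced by a smooth fibre bundle over the circle \cite{Far,Sie}.

\textsc{Sch\"utz}~\cite{Sch1} showed that the chain complex of the universal cover is finitely dominated over $\bZ[\ker\phi]$ if and only if \textsc{Novikov} homology vanishes in all real directions. For \textsc{Laurent} polynomial rings in two variables, \textsc{H\"uttemann} and \textsc{Quinn}~\cite{HQ} replaced this circle of conditions by eight conditions, attached to the proper faces of a square. One would like to know whether polyhedra also decide {\it which\/} directions are good when not all of them are. The model is the following result.

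\begin{theorem}[\textsc{Thurston}~\cite{Thu}]
Let $M$ be a closed orientable aspherical $3$-manifold. There are finitely many open rational polyhedral cones in $H^1(M;\bR)$ whose non-zero lattice points are exactly the fibred classes.
\end{theorem}

Call $U\subseteq\bR^n\setminus\{0\}$ an {\it effectively open cone\/} if some algorithm enumerates non-empty finite sets $F\subset\bZ^n$ such that $U$ is the union of the cones $\{\chi\mid\chi(t)>0\text{ for all }t\in F\}$. Call $U$ {\it symmetric\/} if $U=-U$.

\begin{maintheorem}\label{thm:main}
Let $n\ge2$, and let $U\subset\bR^n$ be a symmetric, effectively open cone. There are a closed smooth aspherical manifold~$M$ of dimension $(n+2)(\max\{n,3\}+1)$ and an epimorphism $\phi\colon\pi_1M\to\bZ^n$ such that, for every non-zero $\chi\in\bZ^n$, the following are equivalent:
\begin{enumerate}[{\rm (a)}]
\item $\chi$ lies in~$U$;
\item the class $\chi\phi$ is fibred;
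\item the covering $M_\chi$ is finitely dominated;
\item the group $\ker\chi\phi$ is finitely presented.
\end{enumerate}
Moreover $\ker\phi$ is of type~$FP$, so that the \textsc{Novikov} homology of~$M$ vanishes for every non-zero $\chi\in\bR^n$.
\end{maintheorem}

The Main Theorem exploits the first condition for finite domination. The second condition is no better behaved.

\begin{theorem}\label{thm:nov}
For each $n\ge2$ there is a solvable linear group~$Q$ of type~$F$ such that the following are equivalent for a subset $U\subseteq\bR^n\setminus\{0\}$:
\begin{enumerate}[{\rm (a)}]
\item $U$ is an effectively open cone;
\item for $P=Q\times\bZ^n$, there is a finite free $\bZ P$-complex~$C$ such that $U$ is the set of those~$\chi$ for which $\Nov P\otimes_{\bZ P}C$ is acyclic;
\item there are a locally indicable group~$G$ of type~$F$ and an epimorphism $G\to\bZ^n$ such that $U=\{\chi\mid H_*(G;\Nov G)=0\}$.
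\end{enumerate}
\end{theorem}

Here ``type~$F$'' means having a finite classifying space, and ``finite free'' means bounded and consisting of finitely generated free modules. Both theorems prescribe the behaviour on a rational subspace of~$H^1$. We make no claim about the classes outside it.

Part~\ref{part:graph} contains a construction used in both proofs. The Main Theorem is proved in Parts~\ref{part:tilings} and~\ref{part:manifolds}: we encode~$U$ in a perfect group by means of tilings, and transfer this group to a manifold by a reflection group trick which preserves finiteness properties of kernels. Theorem~\ref{thm:nov} is proved in Part~\ref{part:machines}, by running $2$-adic machines in the endomorphism ring of a permutation module.

\section{Relation with $\Sigma$-invariants and earlier work}

The set in Theorem~\ref{thm:nov}(c) is the intersection of~$\bR^n$ with the invariant $\Sigma^\infty(G;\bZ)$ of \textsc{Bieri}, \textsc{Neumann}, \textsc{Strebel} and \textsc{Renz}, by the theorem of \textsc{Sikorav} and \textsc{Schweitzer} \cite[Appendix]{Bie}. The invariant~$\Sigma^1$ is rational polyhedral for metabelian groups~\cite{BG}. \textsc{Kielak}~\cite{Kie} proved the same for groups of deficiency one and for $3$-dimensional \textsc{Poincar\'e} duality groups of type~$F$, provided the group ring embeds in a skew field. His method attaches a \textsc{Newton} polytope to a square matrix. Theorem~\ref{thm:nov}(b) shows that no polytope can play this role for longer complexes, even over a torsion-free solvable group.

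Irrational points occur in the complement of~$\Sigma^1$ for certain groups of piecewise linear homeomorphisms~\cite{BNS}. There the complement consists of two rays, and the groups have infinite cohomological dimension. We know of no earlier non-polyhedral example among groups of type~$F$. Closed manifolds with vanishing \textsc{Novikov} homology which do not fibre were constructed, without the requirement of asphericity, by \textsc{Damian}~\cite{Dam}. For homological fibring of aspherical manifolds see~\cite{FIK}.

We borrow several ideas. The passage from flag complexes to finiteness properties is due to \textsc{Bestvina} and \textsc{Brady}~\cite{BB}; for covering complexes and for \textsc{Novikov} homology in that setting see \cite{Lea} and~\cite{Sch2}. The reflection group trick is that of \textsc{Davis}~\cite{Dav}, and our local torus actions are a simple case of the structures of \textsc{Cheeger} and \textsc{Gromov}~\cite{CG}. Effectively closed sets of slopes were enforced by local rules in~\cite{FS}. \textsc{Grabowski}~\cite{Gra} placed \textsc{Turing} machines in group rings using idempotents which come from torsion; in Part~\ref{part:machines} a commensurated subgroup takes the place of torsion.

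\section{Examples}

\begin{example}
The cone $a^2+b^2<c^2$ is effectively open. Hence there is a closed aspherical $20$-manifold with classes $\alpha,\beta,\gamma$ such that, for integers $a,b,c$, the class $a\alpha+b\beta+c\gamma$ is fibred if and only if $a^2+b^2<c^2$. Its fibred classes are not the lattice points of any finite union of open polyhedral cones, rational or not.
\end{example}

\begin{example}
Let $H\subset\mathbb N$ be recursively enumerable but not recursive, and let $U$ be the union of the cones $\pm\{(a,b)\mid |b-ka|<a/2\}$ for $k\in H$. We obtain one closed aspherical $16$-manifold with classes $\alpha,\beta$ such that $\alpha+k\beta$ is fibred if and only if $k\in H$. No algorithm decides which classes of this manifold are fibred.
\end{example}

\part{Conventions. Graph products}\label{part:graph}

We write $T=\bZ^n$, with basis $e_1,\dots,e_n$, and $\bT=\bR^n/\bZ^n$. Modules are left modules. We fix an effectively open cone~$U$, which is symmetric in Parts~\ref{part:tilings} and~\ref{part:manifolds}.

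The boundary of $[-1,1]^n$ is a finite union of unit cubes, called {\it charts}. When working in one chart we permute the coordinates and change their signs so that it becomes $\{(\alpha,1)\mid\alpha\in[0,1]^{n-1}\}$, and we put
\[\Phi=\{\alpha\in[0,1]^{n-1}\mid(\alpha,1)\notin U\}\ .\]
By compactness, the compact rational polytopes in $[0,1]^{n-1}$ which miss~$\Phi$ can be enumerated by an algorithm.

We use \textsc{Brown}'s criteria~\cite{Bro}. Let a group act on a complex, permuting the cells with finitely many orbits. If the complex is acyclic and all cell stabilisers are of type~$FP_\infty$, so is the group. If the complex is simply connected and all cell stabilisers are finitely presented, so is the group. We add an observation:
\begin{equation}\label{eq:orbits}
\parbox{0.82\textwidth}{\it If $\phi\colon G\to T$ maps every cell stabiliser onto~$T$, then every subgroup containing $\ker\phi$ has the same orbits of cells as~$G$.}
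\end{equation}

\section{Graph products of lattices}

Let $Q$ be a group of type~$F$ and let $P=Q\times T$. Let $Y$ be a connected flag complex with a free, cocompact, simplicial action of~$P$. Let $\Gamma$ be generated by copies $T_v$ of~$T$, one for each vertex of~$Y$, subject to $T_v$ and~$T_w$ commuting when $v$ and~$w$ are adjacent. Put
\[G_Y=\Gamma\rtimes P\ ,\]
and let $\phi\colon G_Y\to T$ be the projection on~$P$ and the identity on each~$T_v$.

\begin{proposition}\label{prop:graph}
The group $G=G_Y$ is of type~$F$. Let $\chi\ne0$.
\begin{enumerate}[{\rm (a)}]
\item $H_*(G;\Nov G)=0$ if and only if $\Nov P\otimes_{\bZ P}C_*(Y)$ is acyclic.
\item If $Y$ is acyclic, then $\ker\phi$ is of type~$FP_\infty$.
\item Let $Q=1$ and let $\chi$ be integral. Then $\ker\chi\phi$ is finitely presented if and only if $\pi_1Y$ is normally generated by finitely many $(\ker\chi)$-orbits of loops.
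\end{enumerate}
\end{proposition}

\begin{proof}
The group $\Gamma$ is a right-angled \textsc{Artin} group. Its classifying space is the \textsc{Salvetti} complex $\mathrm{Sal}(Y)=\bigcup_\sigma\bT^\sigma$, with $\sigma$ ranging over the simplices of~$Y$. This has one $P$-fixed vertex and finitely many free orbits of other cells. So its \textsc{Borel} construction is homotopy finite, and $G$ is of type~$F$.

Put $T_\sigma=\prod_{v\in\sigma}T_v$. Let $\cB$ be the order complex of the poset of cosets $\gamma T_\sigma$ in~$\Gamma$, where $\sigma$ may be empty. This is the standard realisation of a right-angled building, and is contractible \cite[Chapter~18]{Dav}. (The case of infinite~$Y$ follows by exhausting~$Y$ with finite full subcomplexes.) Let $\cW$ be the subcomplex spanned by the cosets with $\sigma\neq\emptyset$. The vertex $\{\gamma\}$ has link $\gamma Y\subset\cW$, a subdivided copy of~$Y$, and $\cB$ arises from~$\cW$ by coning off these links. In particular $\cW$ is connected. The group~$G$ permutes the cone points transitively, with stabiliser~$P$. It acts on~$\cW$ with finitely many orbits of cells, and the stabilisers are conjugates of groups $T_\sigma$ with $\sigma\ne\emptyset$. Thus \eqref{eq:orbits} applies to~$\cW$.

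(a) Each of these groups~$T_\sigma$, and also~$P$, has a central element~$g$ with $\chi\phi(g)\ne0$. Then $g-1$ is a unit of~$\Nov G$, so these groups have no homology with coefficients in~$\Nov G$. The equivariant homology of~$\cW$ therefore vanishes, and excision gives
\[H_i(G;\Nov G)\cong H_i^G(\cB,\cW;\Nov G)\cong H_{i-1}\big(\Nov G\otimes_{\bZ P}C_*(Y)\big)\ .\]
Now $\Nov P$ is a subring of~$\Nov G$, and an acyclic finite free complex is contractible; this gives one implication. The other holds because $\Nov P$ is a direct summand of the right $\bZ P$-module~$\Nov G$.

(b) If $Y$ is acyclic then so is~$\cW$, and \textsc{Brown}'s criterion applies.

(c) Put $N=\ker\chi\phi$. Lifting its action to the universal cover of~$\cW$ gives an extension of~$N$ by~$\pi_1\cW$, which is finitely presented by \textsc{Brown}'s criterion. So $N$ is finitely presented if and only if finitely many $N$-orbits of loops normally generate~$\pi_1\cW$. Since $\cB$ is simply connected, $\pi_1\cW$ is normally generated by the loops in the links~$\gamma Y$. The group~$N$ permutes the cone points transitively, with stabiliser $\ker\chi$. This proves ``if''.

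For the converse we construct a retraction. For $\gamma\in\Gamma$ let $\mathrm{In}(\gamma)$ be the set of vertices~$v$ such that some reduced expression of~$\gamma$ starts with a syllable from~$T_v$. By the normal form theorem for graph products~\cite{Gre} this is a simplex, non-empty if $\gamma\neq1$. Send a coset to the union of the sets $\mathrm{In}(\gamma)$ over its elements. If $\gamma_0$ is the shortest element of $\gamma_0T_\sigma$, and all components of $t\in T_\sigma$ are non-trivial, this union is the simplex $\mathrm{In}(\gamma_0t)$. The map preserves order and sends $T_\sigma$ to~$\sigma$. It therefore retracts onto~$Y$ the subcomplex of~$\cB$ spanned by all vertices other than~$\{1\}$. In particular it is null-homotopic on $\gamma Y$ for $\gamma\neq1$.

If $N$ is finitely presented, the $N$-orbits of finitely many loops in~$Y$ normally generate $\pi_1\cW$. Applying the retraction, we see that their $(\ker\chi)$-orbits normally generate~$\pi_1Y$.
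\end{proof}

\part{Tilings control finite presentability}\label{part:tilings}

\section{Tilings of half-spaces}

A {\it tile set\/} consists of a finite set~$\mathcal A$ with a distinguished {\it blank\/} element~$0$, and relations $E_1,\dots,E_n\subseteq\mathcal A\times\mathcal A$ containing $(0,0)$. A {\it tiling\/} is a map $x\colon T\to\mathcal A$ with $(x(t),x(t+e_i))\in E_i$ for all $t$ and~$i$. Its {\it support\/} is $\{t\mid x(t)\neq0\}$.

\begin{theorem}[{\textsc{Durand}, \textsc{Romashchenko}, \textsc{Shen} \cite[Theorem~1]{DRS}; \textsc{Aubrun}, \textsc{Sablik}~\cite{AS}}]\label{thm:drs}
Let $S$ be the set of bi-infinite sequences over a finite alphabet which avoid a recursively enumerable set of words. There are a subshift of finite type on~$\bZ^2$ and a letter-to-letter map whose image consists exactly of the arrays $(i,k)\mapsto w(i)$ with $w\in S$.\qed
\end{theorem}

\begin{lemma}\label{lem:tiles}
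There is a tile set with the following properties.
\begin{enumerate}[{\rm (a)}]
\item For every non-zero $\eta\notin U$ there is a tiling with non-empty support on which $\eta$ is bounded above.
\item The support of a tiling, if non-empty, contains a half-space $\{t\in T\mid\eta(t)\le r\}$ for some non-zero $\eta\notin U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a chart with $\Phi\neq\emptyset$. Let $S$ consist of the sequences $w=(w_1,\dots,w_{n-1})\colon\bZ\to\{0,1\}^{n-1}$ for which some $\alpha\in\Phi$ satisfies
\[\Big|\sum_{i\in J}w_j(i)-\alpha_j|J|\Big|\le1\qquad\text{for all }j\text{ and all finite intervals }J\ .\]
Forbid a word if the polytope of those $\alpha\in[0,1]^{n-1}$ which satisfy its inequalities misses~$\Phi$. The forbidden words can be enumerated, and by compactness they define~$S$.

Place the subshift of Theorem~\ref{thm:drs} in the coordinates $t_1$ and~$t_n$, and require it to be constant in the other directions. For $j<n$ add a layer $d_j$ with values in $\{0,1\}$, required to depend on $t_j$ only, with $d_1=w_1$. For $1<j<n$ add a layer $g_j$ with values in $\{0,1\}$, subject to
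\[g_j(t+e_1+e_j)-g_j(t)=w_j(t_1)-d_j(t_j)\ .\]
This defines a subshift of finite type~$\Omega$ on~$T$. Summing the last rule along diagonals shows that, for each configuration in~$\Omega$, there is $\alpha\in\Phi$ with
\begin{equation}\label{eq:slope}
\Big|\sum_{i\in J}d_j(i)-\alpha_j|J|\Big|\le2\qquad\text{for all }j\text{ and }J\ .
\end{equation}
Conversely, each $\alpha\in\Phi$ gives a configuration $x_\alpha\in\Omega$ with
\[d_j(i)=w_j(i)=\lceil\alpha_j(i+1)\rceil-\lceil\alpha_ji\rceil\ ,\quad g_j(t)=\lceil\alpha_jt_1\rceil-\lceil\alpha_jt_j\rceil-\lfloor\alpha_j(t_1-t_j)\rfloor\ .\]

Now adjoin a blank symbol. Keep the forbidden patterns of~$\Omega$, none of which contains a blank, and add the following rules for $j<n$, in which $d_j$ is read at~$t$:
\begin{itemize}
\item if $t$ is not blank, neither are $t-e_n$, $t-e_j$ and $t+e_j-d_je_n$;
\item if $t$ and $t+e_j$ are not blank, neither is $t+d_je_n$.
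\end{itemize}
The restriction of $x_\alpha$ to the set $t_n+\sum_j\lceil\alpha_jt_j\rceil\le0$, extended by blanks, obeys these rules. The character $(\alpha,1)$ is non-positive on this set.

Consider any configuration which obeys the rules and is not entirely blank. For $v\in\bZ^{n-1}$, its support meets the column over~$v$ in a set $\{t_n\le h(v)\}$, on which each $d_j$ is constant. The rules show that no column is empty and that $h(v+e_j)=h(v)-d_j$. Thus either $h$ is identically~$+\infty$, or it is finite everywhere. Moving a window in the direction $-e_n$ and passing to a limit, we find a configuration of~$\Omega$ with the same layers~$d_j$. By~\eqref{eq:slope}, the support contains a half-space for $\eta=(\alpha,1)$ with $\alpha\in\Phi$.

Finally, take as tiles the admissible patterns on a large cube, with the empty pattern as the blank, and let $E_i$ express agreement on overlaps. This enlarges supports by a bounded amount. Take the union of these tile sets over the charts, identifying only the blanks. In a tiling by the union, the tiles from any one chart, with blanks elsewhere, form a tiling. Properties (a) and~(b) follow.
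\end{proof}

\section{A perfect group which reads tilings}

Identify the tile set of Lemma~\ref{lem:tiles} with a subset of~$\bF_p$, for an odd prime~$p$, so that the blank is~$0$.

\begin{lemma}\label{lem:S}
There are a finitely presented perfect group~$S$, an action of~$T$ on~$S$, and elements $c,\zeta\in S$ such that:
\begin{enumerate}[{\rm (a)}]
\item $\zeta$ is fixed by~$T$, normally generates~$S$, and satisfies $\zeta^p=1$;
\item for every map $x\colon T\to\bF_p$, some non-trivial quotient $S_x$ of~$S$ satisfies $t\cdot c=\zeta^{x(t)}$ for all $t\in T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the following permutations of $T\times\bF_p$. Let $s_t(v,y)=(v+t,y)$ and $\theta(v,y)=(v,2y)$. Let $\delta$ double~$y$, and let $\zeta$ add~$1$ to~$y$, at the points with $v=0$, both fixing all other points. They generate a finitely generated group~$\Pi$, which embeds in a finitely generated non-abelian simple group~$\Pi'$ \cite{Hall}.

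Choose a finite generating set of~$\Pi'$ containing $s_{e_1},\dots,s_{e_n},\theta,\delta,\zeta$. Define a group~$S_1$ on these generators by finitely many relations valid in~$\Pi'$: the $s_{e_i}$ and~$\theta$ commute, $\zeta^p=1$, and each generator is both a product of commutators and a product of conjugates of~$\zeta$. Put
\[S=\langle S_1,b\mid\theta b\theta\inv=b^2\rangle\ ,\qquad c=\delta b\delta\inv b\inv\ .\]
Let $t\in T$ fix $S_1$ and send $b$ to $s_t\inv bs_t$. As $b=\theta b\theta\inv b\inv$, the group~$S$ is perfect and (a) holds.

Given~$x$, let $b_x(v,y)=(v,y+x(v))$. Then $\theta b_x\theta\inv=b_x^2$, so $b\mapsto b_x$ defines a non-trivial homomorphism $S\to\Pi'*_\Pi\mathrm{Sym}(T\times\bF_p)$. It sends $t\cdot c$ to $\zeta^{x(t)}$. Let $S_x$ be its image.
\end{proof}

Recall that a group is {\it superperfect\/} if $H_1=H_2=0$. The universal central extension of a finitely presented perfect group is finitely presented and superperfect. It is functorial and preserves surjections.

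\begin{construction}
Regard $T$ as the vertex set of the standard grid. A {\it labelled vertex\/} is a pair $(t,a)$ with $a\in\mathcal A\setminus\{0\}$. A {\it labelled edge\/} is an edge $\{t,t+e_i\}$ whose ends are labelled by a pair in $E_i\setminus\{(0,0)\}$. For $\lambda$ of either kind, let $S(\lambda)$ be the quotient of~$S$ by the relations $t\cdot c=\zeta^a$, one for each vertex~$t$ of~$\lambda$ with its label~$a$. Let $\tilde S$ and $\tilde S(\lambda)$ be the universal central extensions.

For a vertex~$t$ let $K_t$ be the direct product of the groups $\tilde S(\lambda)$ over its labellings. Define $K_e$ for an edge~$e$ in the same way. If $t$ is an end of~$e$, define $K_t\to K_e$ as follows. Its component at a labelling~$\lambda$ which gives~$t$ the label $a\neq0$ is the projection to $\tilde S(t,a)$ followed by the natural map to~$\tilde S(\lambda)$. Its component at a labelling which gives~$t$ the label~$0$ is trivial.

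Let $K$ be the colimit of this diagram of groups. The group~$T$ acts on the diagram, freely and with finitely many orbits on the indices. Hence $K\rtimes T$ is finitely presented. The pointed homotopy colimit of the classifying spaces has fundamental group~$K$, and has $H_1=H_2=0$ by \textsc{Mayer--Vietoris}. Hence $K$ is superperfect.
\end{construction}

\begin{proposition}\label{prop:K}
Let $\chi\ne0$ be integral. Then $K$ is normally generated by finitely many $(\ker\chi)$-orbits of elements if and only if $\chi\in U$.
\end{proposition}

\begin{proof}
Suppose $\chi\notin U$. Finitely many orbits lie in the subgroup generated by the groups~$K_e$ for the edges~$e$ in some slab $|\chi|\le r$. By Lemma~\ref{lem:tiles}(a) and a translation, there is a tiling~$x$ whose support is non-empty and misses this slab. Map each $K_t$ and~$K_e$ to~$S_x$ by projecting to the factor whose labelling is given by~$x$, or trivially if that labelling is entirely blank. These maps are compatible. They define a surjection $K\to S_x\neq1$ which kills the given orbits.

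Now suppose $\chi\in U$. Let $\bar K$ be the quotient of~$K$ by the normal closure of the groups~$K_t$ with $\chi(t)=0$. Assume that $\bar K\neq1$; we shall extract a tiling. Let $R_\lambda$ be the kernel of $\tilde S\to\tilde S(\lambda)\to\bar K$. Some $R_\lambda$ is a proper subgroup of the finitely generated group~$\tilde S$, and so lies in a maximal normal subgroup~$\mathfrak m$. The group $\tilde S/\mathfrak m$ is non-abelian and simple. Call $\lambda$ {\it alive\/} if $R_\lambda\subseteq\mathfrak m$.

(1) {\it All alive $\lambda$ containing a vertex~$t$ give it the same label.} Indeed $\tilde S/\mathfrak m$ has trivial centre, so it is a quotient of~$S$, and of $S(\lambda)$ for each alive~$\lambda$. In this quotient $\zeta$ has order~$p$, and the label~$a$ is determined by $t\cdot c=\zeta^a$.

(2) {\it If $(t,a)$ is alive, every edge at~$t$ has an alive labelling extending it.} Let $\lambda_1,\dots,\lambda_k$ be the extending labellings. For $g\in\tilde S$, its image in~$\bar K$ through $\tilde S(t,a)$ is the product of its images through the $\tilde S(\lambda_i)$. So $\bigcap R_{\lambda_i}\subseteq R_{(t,a)}\subseteq\mathfrak m$, and in particular $k\ge1$. If no $\lambda_i$ were alive, each $R_{\lambda_i}$ would map onto the perfect group $\tilde S/\mathfrak m$. So would their iterated commutator, which lies in~$\mathfrak m$.

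(3) {\it If an alive labelled edge gives~$t$ the label $a\ne0$, then $(t,a)$ is alive.} In the notation of~(2), let $\lambda_1$ be alive and let $g\in R_{(t,a)}$. The images of the groups $\tilde S(\lambda_i)$ in~$\bar K$ commute with one another, and the product of the images of~$g$ is trivial. Hence $g$ is central modulo~$R_{\lambda_1}$, and so $g\in\mathfrak m$.

Put $x(t)=a$ if $(t,a)$ is alive, and $x(t)=0$ if there is no such~$a$. By (1) and~(3), $x$ is well defined and agrees with every alive labelling. By~(2) it is a tiling. Its support is non-empty and misses $\ker\chi$. By Lemma~\ref{lem:tiles}(b) the support contains a half-space $\eta\le r$ with $0\neq\eta\notin U$. Since $U$ is a symmetric cone, $\eta$ is not a multiple of~$\chi$. Thus $\eta$ is non-zero on the lattice $\ker\chi$, and the half-space meets this lattice. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:L}
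There is a finite complex~$L$ of dimension at most $m=\max\{n,3\}$ with $\pi_1L=K\rtimes T$ whose $T$-cover~$Y$ is acyclic.
\end{lemma}

\begin{proof}
Attach finitely many $1$-cells and $2$-cells to~$\bT$ to obtain the group $K\rtimes T$, and let $Y'\supset\bR^n$ be the $T$-cover. As $K$ is perfect, the boundary map $C_2(Y',\bR^n)\to C_1(Y',\bR^n)$ is onto. So its kernel $H_2Y'$ is finitely generated and stably free over~$\bZ T$. After wedging on finitely many $2$-spheres it is free. Since $H_2K=0$, a basis can be represented by spheres. Attach $3$-cells along them.
\end{proof}

\part{From groups to closed manifolds}\label{part:manifolds}

\section{Manifolds with toral boundary}

Say that an epimorphism $\phi\colon G\to T$ {\it realises~$U$\/} if $\ker\phi$ is of type~$FP_\infty$ and, for integral $\chi\neq0$, the group $\ker\chi\phi$ is finitely presented exactly when $\chi\in U$.

Triangulate the complex~$L$ of Lemma~\ref{lem:L} and subdivide it barycentrically. Then $Y$ is a flag complex, and Propositions~\ref{prop:graph} and~\ref{prop:K} show that $G_Y\to T$ realises~$U$. The usual reflection group trick would lose this property, because its mirrors have trivial fundamental group and \eqref{eq:orbits} fails. We shall use mirrors which are products with tori.

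\begin{definition}
A {\it toral pair\/} consists of a finite aspherical polyhedron~$X$, an epimorphism $\phi\colon\pi_1X\to T$, and a subpolyhedron $Z\subseteq X$ which is a compact, stably parallelisable PL manifold and has acyclic preimage in the universal cover~$\tilde X$. Its boundary $B=\partial Z$ carries a continuous map $p\colon B\to\bR^{2m+1}$ and the following data, for an open cover $O_0,\dots,O_m$ of~$\bR^{2m+1}$.
\begin{enumerate}[{\rm (1)}]
\item For each~$c$ there are a PL map $\theta_c\colon B\to\bT$ and a PL action of a copy $\bT_c$ of~$\bT$ on $B_c=p\inv O_c$. The action translates~$\theta_c$, and it preserves $p$ and every $\theta_{c'}$ with $c'\ne c$. The actions commute.
\item For $I\neq\emptyset$ put $B_I=\bigcap_{c\in I}B_c$ and $\bT_I=\prod_{c\in I}\bT_c$. The fundamental group of every $\bT_I$-orbit in~$B_I$ injects into $\pi_1X$, and $\phi$ maps it onto~$T$.
\end{enumerate}
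\end{definition}

By~(1) we have $B_I\cong\bT_I\times N_I$, where $N_I\subset B_I$ is the common zero set of the $\theta_c$ with $c\in I$. Since the product is a PL manifold, so is~$N_I$.

\begin{lemma}\label{lem:start}
There is a toral pair realising~$U$ with $\dim Z=2m+1+n(m+1)$.
\end{lemma}

\begin{proof}
As $L$ is a barycentric subdivision, its vertices have colours $0,\dots,m$, distinct on each simplex. Let $\lambda_c\colon L\to[0,1]$ be the barycentric coordinate of colour~$c$, and let $\delta=1/(m+2)$. Put
\[\cT=\{(x,\theta)\in L\times\bT^{m+1}\mid\theta_c=0\text{ whenever }\lambda_c(x)<\delta\}\ .\]
This is a compact polyhedron containing $L=L\times0$. Let $X_0$ be obtained by attaching to~$\cT$, along~$L$, the mapping cylinder of a map $L\to\bT$ classifying~$Y$.

We claim that $X_0$ is a classifying space for~$G_Y$. Let $D_\emptyset$ be the mapping cylinder of $Y\to\bR^n$. For a non-empty simplex~$\sigma$ of~$Y$, let $D_\sigma\subset Y$ be the set on which the barycentric coordinates of all vertices of~$\sigma$ are at least~$\delta$. It is star-shaped about the barycentre of~$\sigma$. So all the sets $D_\sigma$, including~$D_\emptyset$, are contractible. The $T$-cover of~$X_0$ which extends $Y\to L$ is
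\[\bigcup_\sigma D_\sigma\times\bT^\sigma\subseteq D_\emptyset\times\mathrm{Sal}(Y)\ .\]
It is built by attaching $D_\sigma\times e$ along $D_\sigma\times\partial e$, for each cell~$e$ of $\mathrm{Sal}(Y)$ with support~$\sigma$. By the gluing lemma, its $T$-equivariant projection to $\mathrm{Sal}(Y)$ is a homotopy equivalence. This proves the claim.

Embed $L$ in $\bR^{2m+1}$, linearly on simplices. Let $Z$ be the closed $\epsilon$-neighbourhood of~$\cT$ in $\bR^{2m+1}\times\bT^{m+1}$ for the maximum metric. The distance from~$\cT$ is a PL function, so for small~$\epsilon$ this is a regular neighbourhood. It is a parallelisable PL manifold. Let $X\simeq X_0$ be the union of~$Z$ and the same mapping cylinder. The complex of the pair $(X,Z)$ over $\bZ G_Y$ is induced from the contractible $\bZ T$-complex $C_*(D_\emptyset,Y)$. Hence $Z$ has acyclic preimage in~$\tilde X$.

Let $p$ and $\theta_c$ be the coordinate projections. Let $O_c$ be the set of points at distance greater than~$\epsilon$ from $\{x\in L\mid\lambda_c(x)\le\delta\}$. These compact subsets of~$L$ have empty common intersection, so the $O_c$ cover $\bR^{2m+1}$ for small~$\epsilon$. If $(x,\theta)$ is within~$\epsilon$ of $(x',\theta')\in\cT$ and $x\in O_c$, then $\lambda_c(x')>\delta$. Hence, over~$O_c$, both $Z$ and its boundary are invariant under translation of~$\theta_c$. This gives~(1). Moving along the segment to $(x',\theta')$ deforms a $\bT_I$-orbit within~$Z$ to an orbit in~$\cT$. The latter represents a conjugate of~$T_\sigma$, for a simplex~$\sigma$ with colours~$I$. This gives~(2).
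\end{proof}

\section{Reflection in toral mirrors. Proof of the main theorem}

\begin{lemma}\label{lem:reflect}
Given a toral pair realising~$U$ with $B\ne\emptyset$, there is another one, of the same dimension and realising~$U$, for which fewer of the sets~$B_I$ are non-empty.
\end{lemma}

\begin{proof}
Choose $I$ maximal with $B_I\neq\emptyset$. Then $B_I$ misses $B_c$ for $c\notin I$. Shrink the cover to an open cover $(O_c')$ with $\overline{O_c'}\subseteq O_c$, and let $B_c'$ and $B_I'$ be the corresponding subsets of~$B$. The closure of~$B_I'$ is a compact subset of~$B_I$. So there is a compact PL submanifold $N\subseteq N_I$ of codimension zero with $B_I'\subseteq\bT_I\times\operatorname{int}N$.

Triangulate $N$ as a barycentric subdivision, with vertex set~$V$. Let $N_v$ be the dual cell of $v\in V$, and take the sets $\bT_I\times N_v$ as mirrors. Put
\[X^*=\big((\bZ/2)^V\times X\big)/\!\sim\ ,\]
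where $(g,x)\sim(g+v,x)$ when $x$ lies in the mirror of~$v$. Define $Z^*\subseteq X^*$ in the same way. Pull back $\phi$, $p$ and the $\theta_c$ along the folding map $X^*\to X$.

{\it The manifold.} As in \cite[\S11.1]{Dav}, the mirrors and the rest of~$B$ make $Z$ a PL manifold with corners. Thus $Z^*$ is a compact PL manifold, obtained by repeatedly doubling along submanifolds of codimension zero in the boundary. Such a double of a manifold~$Z'$ embeds with codimension zero in $\partial(Z'\times[0,1])$. So $Z^*$ is stably parallelisable.

Its boundary is the preimage of $B\setminus(\bT_I\times\operatorname{int}N)$. Each mirror is invariant under~$\bT_c$ for $c\in I$, and misses $B_c$ for $c\notin I$. So the actions lift to the parts of $\partial Z^*$ over the sets~$O_c'$, and satisfy~(1). Folding maps orbits isomorphically to orbits, which gives~(2). The set indexed by~$I$ has become empty, and no empty set has become non-empty.

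{\it Asphericity.} Put $G=\pi_1X$. By~(2), the preimage of $\bT_I\times N$ in~$\tilde X$ is a bundle with fibre $\bR^{n|I|}$ over a covering~$\bar N$ of~$N$. The complex $\bar N$ is a barycentric subdivision, hence flag. The components of the lifted mirrors correspond to its vertices. A family of them has contractible intersection if it spans a simplex, and empty intersection otherwise.

Let $W$ be the right-angled \textsc{Coxeter} group with nerve~$\bar N$. Reflecting $\tilde X$ by~$W$ in the lifted mirrors gives a contractible space \cite[Chapter~9]{Dav}; for infinite~$\bar N$ one passes to a direct limit. As in \cite[\S11.1]{Dav}, this space covers~$X^*$, with group
\[G^*=\ker\big(W\rtimes G\to(\bZ/2)^V\big)\ .\]
So $X^*$ is aspherical. The chain complex of its universal cover relative to the preimage of~$Z^*$ is a direct sum of copies of the corresponding complex for $(X,Z)$. Hence that preimage is acyclic.

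{\it Finiteness properties.} Extend $\phi$ to $W\rtimes G$, trivially on~$W$. This group acts on the contractible \textsc{Davis} complex of~$W$, the order complex of its spherical cosets, with finitely many orbits of cells. The stabiliser in~$G$ of a non-empty simplex of~$\bar N$ is the fundamental group of a $\bT_I$-orbit. So, up to conjugacy, a cell stabiliser is either $G$ or the product of a finite group with such a free abelian group. By~(2), all of them map onto~$T$.

Let $H$ be $\ker\phi$ or $\ker\chi\phi$ in~$G$. By \eqref{eq:orbits} and \textsc{Brown}'s criteria, $W\rtimes H$ is of type~$FP_\infty$ if $H$ is, and finitely presented if $H$ is. Conversely, if $W\rtimes H$ is finitely presented then so is its retract~$H$. The corresponding kernel in~$G^*$ has finite index in $W\rtimes H$. Hence $G^*\to T$ realises~$U$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Lemmas~\ref{lem:start} and~\ref{lem:reflect} there is a toral pair $(X,Z)$ realising~$U$ in which $Z$ is closed. Being stably parallelisable, $Z$ can be smoothed~\cite{HM}. Put $G=\pi_1X$. The preimage of~$Z$ in~$\tilde X$ is acyclic, so $\pi_1Z$ maps onto the finitely presented group~$G$ with perfect kernel.

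As $\dim Z\ge5$, the plus construction for manifolds \cite[\S3]{GT} gives a smooth cobordism from~$Z$ to a closed manifold~$Z^+$. Its fundamental group is~$G$, it has no homology over~$\bZ G$ relative to~$Z$, and it deformation retracts to~$Z^+$. Its universal cover is therefore acyclic, hence contractible. So $Z^+$ is a closed smooth aspherical manifold with group~$G$.

Let $M=Z^+\times S^1$, with $\phi$ trivial on the second factor. This multiplies all kernels by~$\bZ$, so $\phi$ still realises~$U$. Thus (a) and~(d) are equivalent. The group $\ker\phi$ is of type~$FP_\infty$ and has finite cohomological dimension, so it is of type~$FP$. The same then holds for every $\ker\chi\phi$, and the \textsc{Novikov} homology vanishes by~\cite{Sch1}. Clearly (b) implies~(d), and (d) implies~(c) by \textsc{Wall}'s theorem.

Assume~(c); we may take $\chi$ primitive. The retract $Z^+_\chi$ of~$M_\chi$ is finitely dominated too. By \textsc{Farrell} and \textsc{Siebenmann} \cite{Far,Sie}, the only obstruction to fibring is the \textsc{Whitehead} torsion of the canonical homotopy equivalence between the manifold and the mapping torus of the deck transformation of its infinite cyclic cover. For~$M$, this equivalence is the product of the one for~$Z^+$ with the identity of~$S^1$. The circle has \textsc{Euler} characteristic zero, so the torsion vanishes by the product formula~\cite{KS}. This proves~(b).
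\end{proof}

\part{Machines control Novikov homology}\label{part:machines}

\section{Machines with $2$-adic registers}

We work in a fixed chart. A {\it register\/} holds an element of the ring~$\bZ_2$ of $2$-adic integers. There are $n$ {\it parameter\/} registers $u,\xi_1,\dots,\xi_{n-1}$, which never change.

A {\it machine\/} has finitely many states and finitely many private registers. For some combinations of a state and of parities of the private registers it has an instruction. An instruction specifies a new state, a {\it weight\/} in~$T$, and for each private register~$r$ an update
\begin{equation}\label{eq:update}
r\mapsto2^kr+(\text{a }\bZ[\tfrac12]\text{-linear combination of the parameters})\ ,\qquad k\in\bZ\ ,
\end{equation}
which keeps the contents in~$\bZ_2$. The machine halts if it has no instruction, or if $u$ is even. A {\it run\/} may start in any configuration. Its {\it height\/} with respect to~$\chi$ is the value of~$\chi$ on the sum of its weights.

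Scaling all registers by a unit of~$\bZ_2$ does not affect the sequence of instructions, so in this section we take $u=1$. If $\xi_j=\sum_{i\ge0}2^i\xi_{j,i}$ is the binary expansion, put
\[\alpha_j(\xi)=\sum_{i\ge0}2^{-i-1}\xi_{j,i}\in[0,1]\ .\]

\begin{definition}
A machine {\it rises at~$\xi$\/} if, for some~$k$, all runs of length~$k$ with parameters near~$\xi$ have positive height. It {\it has valleys at~$\xi$\/} if for every~$R$ there is a run $c_0,\dots,c_L$ with parameters~$\xi$ such that:
\begin{itemize}
\item the accumulated height attains its minimum at exactly one~$c_i$;
\item the height at $c_0$ exceeds this minimum by more than~$R$;
\item either the machine halts at~$c_L$, or the height at the next configuration exceeds the minimum by more than~$R$.
\end{itemize}
\end{definition}

\begin{construction}
A {\it program\/}~$\Pi$ is a deterministic finite automaton with two counters and a one-way input, whose $i$th symbol is $(\xi_{1,i},\dots,\xi_{n-1,i})$. In its step number $i=0,1,\dots$ it consumes at most one symbol and outputs a number $o_i\in\{1,2,3\}$. It may halt.

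Given $\Pi$ and $\rho\in T$ we define a machine, called a {\it clock}. Its states are those of~$\Pi$ and a state {\it carry}. Its registers are $x,c,a,b,y_1,\dots,y_{n-1}$. The counters of~$\Pi$ are the $2$-adic valuations of $a$ and~$b$, changed by doubling and halving and tested by parity. The current input symbol is the tuple of parities~$\epsilon_j$ of the~$y_j$, and is consumed by $y_j\mapsto(y_j-\epsilon_ju)/2$. The instructions are as follows.
\begin{enumerate}[{\rm (1)}]
\item In state {\it carry\/} with $x$ odd: $x\mapsto(x-u)/2$, $c\mapsto2c$, $y_j\mapsto2y_j$. The state is unchanged and the weight is~$e_n$.
\item In state {\it carry\/} with $x$ even: $x\mapsto x+u$, $y_j\mapsto y_j+\xi_j$, $a\mapsto2a+u$, $b\mapsto2b+u$. Enter the initial state of~$\Pi$. The weight is~$e_n$.
\item In a state of~$\Pi$ with $c$ even: $c\mapsto c/2$, $x\mapsto2x$, and perform one step of~$\Pi$, halting if $\Pi$ does. The weight is $e_n$ times the output.
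\item In a state of~$\Pi$ with $c$ odd: enter {\it carry}. The weight is~$\rho$.
\end{enumerate}
\end{construction}

Call step~(4) a {\it reset}. A {\it round\/} is a run which starts in state {\it carry\/} with $c$ odd and ends with the next reset. Suppose that, at its start, the binary expansion of~$x$ begins with exactly $s$ ones. Step~(1) is performed $s$ times. After step~(2) both counters are zero and $y_j\equiv\xi_j\bmod2^s$. Step~(3) then carries out the first $s$ steps of~$\Pi$ on the correct input. At the end $c$ is restored and $x$ has become $x+1$.

Let $\chi(e_n)=1$, and put $\kappa_i=1+o_i\in[2,4]$. The round has height
\begin{equation}\label{eq:round}
1+\chi(\rho)+\sum_{i<s}\kappa_i\ .
\end{equation}
Note that $i<s$ if and only if $x\equiv-1\bmod2^{i+1}$. If $\Pi$ does not halt on~$\xi$, define the {\it drift\/} by
\[\mu=1+\chi(\rho)+\sum_{i\ge0}2^{-i-1}\kappa_i\ .\]

\begin{lemma}\label{lem:clock}
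Let $\chi(e_n)=1$. If $\Pi$ halts on~$\xi$, or if $\mu>0$, the clock rises at~$\xi$. If $\Pi$ does not halt on~$\xi$ and $\mu=0$, it has valleys at~$\xi$.
\end{lemma}

\begin{proof}
Put $q=|\chi(\rho)|$. A run of length~$k$ consists of an initial part with at most one reset, $J\ge0$ consecutive rounds, and a final part without reset. Every step other than a reset has height at least~$1$. So the run has height at least
\begin{equation}\label{eq:crude}
k-(J+1)(q+1)\ .
\end{equation}
Suppose $\Pi$ halts on~$\xi$ after fewer than~$r$ steps. For parameters congruent to~$\xi$ modulo~$2^r$, no round with $s\ge r$ can be completed. So $J<2^r$, and \eqref{eq:crude} is positive for large~$k$.

Suppose $\mu>0$. Choose $r$ such that $\mu_r=1+\chi(\rho)+\sum_{i<r}2^{-i-1}\kappa_i>0$, and again take parameters congruent to~$\xi$ modulo~$2^r$. At least $2^{-i-1}J-1$ of the rounds have $s>i$. By~\eqref{eq:round} the height is at least $J\mu_r-4r-q$. This is positive for large~$J$, while for bounded~$J$ and large~$k$ we use~\eqref{eq:crude}.

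Suppose $\mu=0$. Start in state {\it carry\/} with $x=0$ and $c=1$. The height after $J$ rounds is
\[h(J)=J\big(1+\chi(\rho)\big)+\sum_i\kappa_i\lfloor2^{-i-1}J\rfloor=-\sum_i\kappa_i\{2^{-i-1}J\}\ ,\]
where braces denote fractional parts. On $0\le J<2^r$ this has a strict minimum at $J=2^r-1$, of value at most~$-r$. Moreover $h(0)=0$ and $h(2^r)\ge-4$. Within a round the height increases strictly until the reset. So the first $2^r$ rounds, without the last reset, give the required run for large~$r$.
\end{proof}

We use the following $4n-3$ machines, with disjoint sets of private registers.
\begin{itemize}
\item For $j<n$ and each sign, a {\it guard\/} with one register. It halves the register if that is even, with weight $\pm e_j-2e_n$, and halts otherwise.
\item For $j<n$ and each sign, the clock with outputs $o_i=2\pm\xi_{j,i}$ and with $\rho=-4e_n\mp e_j$. Its drift is $\pm(\alpha_j(\xi)-\chi(e_j))$.
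\item The {\it checker}: the clock with all outputs~$1$ and $\rho=-3e_n$ whose program halts if and only if $\alpha(\xi)\notin\Phi$. When the program does not halt, the drift is~$0$.
\end{itemize}
The last program searches for an initial segment of the input whose closed dyadic box misses~$\Phi$. Two counters suffice for this, by \textsc{Minsky}'s simulation of a work tape~\cite{Min}.

\begin{lemma}\label{lem:family}
Let $\chi\neq0$. If $\chi=(\alpha,1)$ with $\alpha\in\Phi$, there is $\xi$ at which all the machines have valleys. If $\chi$ is not a positive multiple of such a character, then at every~$\xi$ some machine rises.
\end{lemma}

\begin{proof}
In the first case choose $\xi$ with $\alpha(\xi)=\alpha$. All clocks have drift zero. Each step of a guard has height at most~$-1$, so starting it at $2^L$ gives valleys.

In the second case we are done if the weight of some guard has positive height. Otherwise $|\chi(e_j)|\le2\chi(e_n)$ for all $j<n$, so we may rescale to $\chi(e_n)=1$. If $\alpha(\xi)\notin\Phi$, the checker rises. If $\alpha(\xi)\in\Phi$, then $\alpha_j(\xi)\ne\chi(e_j)$ for some~$j$, and one of the other clocks has positive drift.
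\end{proof}

\section{Algebraic mapping tori from machines}

Let $D$ be the total number of registers, parameters included; it depends on~$n$ only. Let $H\le\mathrm{GL}_D(\bZ[\frac12])$ be generated by the scalar~$2$ and all updates of the form~\eqref{eq:update}. Let $A'\cong\bZ[\frac12]^D$ be the group of linear forms in the registers, and $A\cong\bZ^D$ the subgroup of integral forms. Put
\[Q=A'\rtimes H\ ,\qquad P=Q\times T\ .\]
The normal subgroup $A'\rtimes\langle2\rangle$ of~$Q$ is an ascending HNN extension of~$\bZ^D$. The quotient is a product of $D-n$ groups $\bZ[\frac12]^n\rtimes\bZ$ of the same kind. So $Q$ is solvable, linear, locally indicable and of type~$F$.

\begin{proposition}\label{prop:complex}
For every odd prime~$\ell$ there is a finite free $\bZ P$-complex~$C$, concentrated in degrees $0$ to $\lambda=4n-2+D$, such that for all $\chi\neq0$ the homology of $\Nov P\otimes_{\bZ P}C$ is annihilated by~$\ell$, and vanishes if and only if $\chi\in U$.
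\end{proposition}

\begin{proof}
We construct one complex for each chart, which fails to be acyclic exactly on the rays through $\Phi\times\{1\}$. The direct sum is the required complex.

{\it The module.} Let $\Sigma$ be the product of the state sets of our machines. Let $\mathcal M$ consist of the locally constant, compactly supported functions
\[f\colon H\times\Sigma\times\bZ_2^D\to\bar\bF_\ell\qquad\text{with}\qquad f(h,s,\ell x)=f(h,s,x)^\ell\ ,\]
where $H$ and $\Sigma$ are discrete. Fix a character $\psi\colon\bQ_2\to\bar\bF_\ell^\times$ with kernel~$\bZ_2$. Let $H$ act by left translation, and let $a\in A'$ act by multiplication with $\psi(a(hx))$. This makes $\mathcal M$ a $\bZ Q$-module.

The functions $x\mapsto\psi(a(x))$, for $a\in A'/A$, form a basis of the locally constant functions on~$\bZ_2^D$. The displayed condition says that the coefficients in this basis lie in~$\bF_\ell$. Hence $\mathcal M\cong\bF_\ell[Q/A]^\Sigma$. As $A\cong\bZ^D$, this module has a finite free resolution of length $D+1$.

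Let $\widehat{\mathcal M}$ be the group of series $\sum_{t\in T}f_t\,t$, with $f_t\in\mathcal M$, having finitely many terms below each level of~$\chi$. Forming such series is an exact functor, and on finitely generated free $\bZ Q$-modules it agrees with $\Nov P\otimes_{\bZ Q}-$. Therefore $\Nov P\otimes_{\bZ P}\mathcal M[T]=\widehat{\mathcal M}$, and the higher Tor groups vanish. We regard elements of $\mathcal M[T]$ and~$\widehat{\mathcal M}$ as functions on $H\times T\times\Sigma\times\bZ_2^D$.

{\it The operators.} The $i$th machine defines a partial map
\[\tau_i(h,t,s,x)=(hg\inv,\,t-w,\,s',\,gx)\ ,\]
where its instruction at $(s,x)$ has update $g\in H$, weight~$w$ and new state~$s'$. Put $\beta_if=f\circ\tau_i$, with value~$0$ where the machine halts. The map $\tau_i$ preserves~$hx$, and commutes with left translation and with scaling~$x$ by~$\ell$. It is given by finitely many formulae on clopen sets. So $\beta_i$ is a $\bZ P$-endomorphism of~$\mathcal M[T]$. The machines share only the parameters, so the $\tau_i$ commute, and so do the~$\beta_i$.

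Form the \textsc{Koszul} complex of the $4n-3$ operators $1-\beta_i$ on~$\mathcal M[T]$. It is quasi-isomorphic to a finite free complex~$C$ in degrees $0$ to~$\lambda$. The homology of $\Nov P\otimes_{\bZ P}C$ is the \textsc{Koszul} homology of the same operators on~$\widehat{\mathcal M}$, and is annihilated by~$\ell$.

{\it Vanishing.} Suppose $\chi$ is in the second case of Lemma~\ref{lem:family}. By compactness the parameter space has a finite clopen partition, into the set where $u$ is even and sets given by congruences on~$\xi/u$, such that on each piece all runs of some fixed length~$k$ of some machine~$i$ have positive height. The partition splits $\widehat{\mathcal M}$ into summands preserved by all the operators. On such a summand $\beta_i^k$ raises the level by at least a fixed positive amount, so $1-\beta_i$ has the inverse $\sum_{j\ge0}\beta_i^j$. The \textsc{Koszul} homology vanishes.

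{\it Non-vanishing.} Suppose that all machines have valleys at~$\xi$. Let $e$ be the indicator function of the set where $h=1$ and $t=0$. If $H_0$ vanishes, then
\begin{equation}\label{eq:H0}
e=\sum_i(f_i-f_i\circ\tau_i)
\end{equation}
for some $f_i\in\widehat{\mathcal M}$. Choose $R$ such that all $f_i$ vanish where $\chi(t)<-R$. For the $i$th machine choose a valley for this~$R$, of length~$L_i$, with heights $h_i(k)$ and minimum at~$k_i^*$. Start all machines at the beginnings of their valleys, at a point~$z$, and put
\[z(k)=\Big(\prod_i\tau_i^{k_i}\Big)z\qquad(0\le k_i\le L_i)\ .\]
Choose the coordinates $h$ and~$t$ of~$z$ so that those of $z(k^*)$ are $1$ and~$0$. At $z(k)$ we then have $\chi(t)=-\sum_i\big(h_i(k_i)-h_i(k_i^*)\big)$.

Sum \eqref{eq:H0} over all $z(k)$. The left side gives~$1$, as the minima are strict. The $i$th term on the right telescopes in~$k_i$. What remains are values of~$f_i$ at $k_i=0$ and, unless the machine halts, at $k_i=L_i+1$. At all these points $\chi(t)<-R$. So the right side gives~$0$, a contradiction.
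\end{proof}

\section{Realising complexes. Proof of Theorem~\ref{thm:nov}}

A chain complex need not come from a space, but the obstructions involve only small primes. Let $\nu$ be the product of the orders of the stable homotopy groups of spheres $\pi_1^s,\dots,\pi_\lambda^s$.

\begin{lemma}\label{lem:realise}
Let $C$ be a finite free $\bZ P$-complex in degrees $0$ to~$\lambda$, and let $\ell$ be a prime not dividing~$\nu$. There is a connected based $P$-CW complex~$E$, with finitely many orbits of cells, all free except the base point, whose reduced chain complex is homotopy equivalent to a shift of $\mathrm{Cone}(\ell\colon C\to C)$.
\end{lemma}

\begin{proof}
Let $C'$ be $C$ with its differential~$\partial$ replaced by~$\nu\partial$. We realise $C'$, shifted by $k=\lambda+2$, starting from a wedge of $k$-spheres. Suppose $E_j$ realises the part of degree at most $j<\lambda$. For a basis element $b\in C_{j+1}$, the cycle $\partial b$ defines a class in $H_{k+j}(E_j)$.

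Consider the \textsc{Atiyah--Hirzebruch} spectral sequence for the stable homotopy of the $(k-1)$-connected space~$E_j$. The differentials leaving $H_{k+j}(E_j)$ land in groups annihilated by $|\pi_1^s|,\dots,|\pi_{j-1}^s|$ respectively. So $\nu\partial b$ is stably spherical, and hence spherical by \textsc{Freudenthal}'s theorem. Attach a free orbit of cells along a representative, for each~$b$. This completes the induction.

Let $E$ be the smash product of $E_\lambda$ with a finite \textsc{Moore} space for~$\bZ/\ell$. Its reduced chain complex is a shift of $\mathrm{Cone}(\ell\colon C'\to C')$, which is quasi-isomorphic to $C'/\ell$. Rescaling by powers of~$\nu$ identifies $C'/\ell$ with~$C/\ell$. Quasi-isomorphic finite free complexes are homotopy equivalent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nov}]
Assume~(a). Choose an odd prime $\ell\nmid\nu$. Proposition~\ref{prop:complex} gives a complex~$C$ as in~(b). As its \textsc{Novikov} homology is annihilated by~$\ell$, the cone of~$\ell$ on~$C$ is acyclic over $\Nov P$ for the same characters as~$C$.

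Take $E$ as in Lemma~\ref{lem:realise}. Since $P$ is of type~$F$, the \textsc{Borel} construction $EP\times_PE$ is homotopy equivalent to a finite simplicial complex. Let $Y$ be the $P$-cover of its barycentric subdivision. Then $C_*(Y)\simeq C_*(EP)\oplus\tilde C_*(E)$, and the first summand is acyclic over every~$\Nov P$. By Proposition~\ref{prop:graph}(a), the \textsc{Novikov} homology of $G_Y$ vanishes exactly on~$U$. This group is an extension of~$P$ by a right-angled \textsc{Artin} group, so it is locally indicable. This proves~(c).

For the converse implications, let $C$ be any finite free complex over the group ring of a finitely presented group~$G$ with an epimorphism~$\phi$ to~$T$. It is acyclic over $\Nov G$ if and only if there is a $\bZ G$-linear map~$s$ of degree~$1$ such that all matrix entries of $1-\partial s-s\partial$ are supported where $\chi\phi>0$. Indeed, one obtains $s$ by truncating a contraction; and given~$s$, the null-homotopic map $\partial s+s\partial$ is inverted by a geometric series.

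Equalities in $\bZ G$ can be enumerated. So we can enumerate the non-empty finite sets $F\subset T$ for which some~$s$ has all those entries supported in $\phi\inv F$. The corresponding cones cover exactly the set of acyclic directions. Hence (b) and~(c) each imply~(a).
\end{proof}

\begin{thebibliography}{Sch2}

\bibitem[AS]{AS} N.~Aubrun and M.~Sablik, \emph{Simulation of effective subshifts by two-dimensional subshifts of finite type}, Acta Appl. Math. \textbf{126} (2013).

\bibitem[BB]{BB} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. \textbf{129} (1997).

\bibitem[Bie]{Bie} R.~Bieri, \emph{Deficiency and the geometric invariants of a group}, with an appendix by P.~Schweitzer, J. Pure Appl. Algebra \textbf{208} (2007).

\bibitem[BG]{BG} R.~Bieri and J.~R.~J. Groves, \emph{The geometry of the set of characters induced by valuations}, J. Reine Angew. Math. \textbf{347} (1984).

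\bibitem[BNS]{BNS} R.~Bieri, W.~D. Neumann and R.~Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. \textbf{90} (1987).

\bibitem[Bro]{Bro} K.~S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra \textbf{44} (1987).

\bibitem[CG]{CG} J.~Cheeger and M.~Gromov, \emph{Collapsing Riemannian manifolds while keeping their curvature bounded.~I}, J. Differential Geom. \textbf{23} (1986).

\bibitem[Dam]{Dam} M.~Damian, \emph{Formes ferm\'ees non singuli\`eres et propri\'et\'es de finitude des groupes}, Ann. Sci. \'Ecole Norm. Sup. \textbf{33} (2000).

\bibitem[Dav]{Dav} M.~W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[DRS]{DRS} B.~Durand, A.~Romashchenko and A.~Shen, \emph{Effective closed subshifts in 1D can be implemented in 2D}, Fields of Logic and Computation, Lecture Notes in Comput. Sci. \textbf{6300} (2010); arXiv:1003.3103.

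\bibitem[Far]{Far} F.~T. Farrell, \emph{The obstruction to fibering a manifold over a circle}, Indiana Univ. Math. J. \textbf{21} (1971).

\bibitem[FS]{FS} T.~Fernique and M.~Sablik, \emph{Weak colored local rules for planar tilings}, Ergodic Theory Dynam. Systems \textbf{39} (2019).

\bibitem[FIK]{FIK} S.~P. Fisher, G.~Italiano and D.~Kielak, \emph{Virtual fibring of Poincar\'e-duality groups}, arXiv:2506.14666.

\bibitem[Gra]{Gra} \L.~Grabowski, \emph{On Turing dynamical systems and the Atiyah problem}, Invent. Math. \textbf{198} (2014).

\bibitem[Gre]{Gre} E.~R. Green, \emph{Graph products of groups}, Ph.D. thesis, University of Leeds, 1990.

\bibitem[GT]{GT} C.~R. Guilbault and F.~C. Tinsley, \emph{Manifolds with non-stable fundamental groups at infinity,~III}, Geom. Topol. \textbf{10} (2006).

\bibitem[Hal]{Hall} P.~Hall, \emph{On the embedding of a group in a join of given groups}, J. Austral. Math. Soc. \textbf{17} (1974).

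\bibitem[HM]{HM} M.~W. Hirsch and B.~Mazur, \emph{Smoothings of piecewise linear manifolds}, Ann. of Math. Studies \textbf{80}, 1974.

\bibitem[HQ]{HQ} T.~H\"uttemann and D.~Quinn, \emph{Finite domination and Novikov rings. Laurent polynomial rings in two variables}, arXiv preprint, November 2012.

\bibitem[Kie]{Kie} D.~Kielak, \emph{The Bieri--Neumann--Strebel invariants via Newton polytopes}, Invent. Math. \textbf{219} (2020).

\bibitem[KS]{KS} K.~W. Kwun and R.~H. Szczarba, \emph{Product and sum theorems for Whitehead torsion}, Ann. of Math. \textbf{82} (1965).

\bibitem[Lea]{Lea} I.~J. Leary, \emph{Uncountably many groups of type $FP$}, Proc. London Math. Soc. \textbf{117} (2018).

\bibitem[Min]{Min} M.~L. Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem[Ran]{Ran} A.~Ranicki, \emph{Finite domination and Novikov rings}, Topology \textbf{34} (1995).

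\bibitem[Sch1]{Sch1} D.~Sch\"utz, \emph{Finite domination, Novikov homology and nonsingular closed $1$-forms}, Math. Z. \textbf{252} (2006).

\bibitem[Sch2]{Sch2} D.~Sch\"utz, \emph{Novikov homology of HNN-extensions and right-angled Artin groups}, Algebr. Geom. Topol. \textbf{9} (2009).

\bibitem[Sie]{Sie} L.~C. Siebenmann, \emph{A total Whitehead torsion obstruction to fibering over the circle}, Comment. Math. Helv. \textbf{45} (1970).

\bibitem[Thu]{Thu} W.~P. Thurston, \emph{A norm for the homology of $3$-manifolds}, Mem. Amer. Math. Soc. \textbf{59} (1986), no.~339.

\bibitem[Wal]{Wall} C.~T.~C. Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. \textbf{81} (1965); \emph{II}, Proc. Roy. Soc. London Ser.~A \textbf{295} (1966).

\end{thebibliography}

\end{document}
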